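\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb H^3}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\bk}{\backslash}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\pr}{\mathsf p}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Maximal Spectral Gaps for Apollonian Covers and Kleinian Packings}
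\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on almost every finite cover of the Apollonian manifold, the Patterson-Sullivan function is still the only square-integrable eigenfunction of the Laplacian. More precisely, on compact subsets of $\Re s>\delta/2$ the new part of the resolvent of a random cover is holomorphic and uniformly bounded, and no sequence of covers has such bounds past $\delta/2$. We also show that every finite circle packing with triangular gaps extends to infinitely many transitive Kleinian packings with a maximal spectral gap.
\end{abstract}

\maketitle

\section{Introduction}

Answering a question of Sarnak \cite{Sar}, Kelmer, Kontorovich and Lutsko \cite{KKL} proved that the quotient of $\HH$ by the full symmetry group of the Apollonian packing has a \emph{maximal spectral gap}: its Laplacian has no eigenvalue besides the base eigenvalue $\lambda_0=\delta(2-\delta)$, where $\delta\approx1.3057$. Their proof relies on Selberg's eigenvalue conjecture for one lattice of small covolume. The purpose of this paper is to show that the maximal gap persists when the convex core is arbitrarily large, and is in fact typical.

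Let $\cA$ be the orientation-preserving subgroup of the group generated by reflections in the four circles dual to four mutually tangent circles of the packing. It is free of rank three, and has index $48$ in the full symmetry group.

\begin{theorem}[Spectral Gap for Apollonian Covers]\label{thm:main}
For a proportion $1-O(1/N)$ of the subgroups $\G'<\cA$ of index $N$, the simple eigenvalue $\lambda_0\approx0.9065$ is the only eigenvalue of the Laplacian on $L^2(\G'\bk\HH)$.
\end{theorem}

Eigenfunctions lift to finite covers, so the conclusion for any one $\G'$ contains the theorem of \cite{KKL}. The construction can also be iterated.

\begin{corollary}\label{cor:tower}
There are finite-index subgroups $\cA=\G_0>\G_1>\G_2>\cdots$ with trivial intersection such that every $\G_j\bk\HH$ has a maximal spectral gap.
\end{corollary}

Theorem \ref{thm:main} comes from a more general statement, which reaches past the continuous spectrum. Call $\G<\Isom(\HH)$ \emph{admissible} if it is torsion-free, geometrically finite and of infinite covolume, has no cusp of rank two, and has critical exponent $\delta>1$. Let $r$ be the distance to the convex hull of its limit set. For $\G'<\G$ of finite index, the weighted resolvent
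$$
\sR(s)=e^{-r/2}\,(\Delta-s(2-s))^{-1}e^{-r/2}
$$
on $L^2(\G'\bk\HH)$ continues meromorphically to $\Re s>1/2$, and its poles are called resonances. Write $\sR^{\rm new}_{\G'}(s)$ for its restriction to the orthogonal complement of the $\G$-invariant functions.

\begin{theorem}\label{thm:general}
Let $\G$ be admissible.
\begin{enumerate}
\item[(a)] Suppose that $\G$ is free, and let $B\subset\{\Re s>\delta/2\}$ be compact. There is $C=C(\G,B)$ such that, for a proportion $1-O_{\G,B}(1/N)$ of the subgroups $\G'$ of index $N$, the operator $\sR^{\rm new}_{\G'}(s)$ has no pole in $B$ and has norm at most $C$ there.
\item[(b)] Let $\G_j<\G$ be any subgroups whose indices are finite and tend to infinity. There is no complex neighborhood of $[\delta/2,3]$ on which the operators $\sR^{\rm new}_{\G_j}(s)$ are holomorphic and uniformly bounded.
\end{enumerate}
\end{theorem}

Since $\delta/2<1$, we may take $B=[1,2]$ in (a), which rules out all new eigenvalues. Part (b) says that the abscissa $\delta/2$ in (a) is optimal. It concerns the uniform bound only: we do not prove that new poles accumulate at $\delta/2$. We also make no claim that congruence subgroups are among the good subgroups in (a).

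The groups in Theorem \ref{thm:main} all belong to one packing. Our last result produces many different packings.

\begin{theorem}\label{thm:packings}
Let $\cD$ be a finite collection of at least four round discs in $\mathbb S^2$ with disjoint interiors, all of whose gaps are triangles. Then $\cD$ is contained in infinitely many M\"obius-inequivalent transitive Kleinian packings whose full symmetry groups have a maximal spectral gap. The convex cores of these groups have unbounded volume.
\end{theorem}

To obtain such examples from the comparison with the supergroup in \cite{KKL}, one would need lattices of unbounded covolume with $\lambda_1\ge1$. We use this bound only for $\PSL_2(\Z[i])$.

The closest precedent for Theorem \ref{thm:general}(a) concerns convex cocompact surfaces. There, new resonances of random covers were excluded from compact subsets of $\Re s>3\delta/4$ by Magee-Naud \cite{MN}, and of $\Re s>\delta/2$ by Calder\'on-Magee-Naud \cite{CMN}, using transfer operators. The idea of feeding the Bordenave-Collins theorem \cite{BC} into a parametrix is due to Hide-Magee \cite{HM}. Hide, Petri, Roig-Sanchis and Thomas \cite{HPRT} have applied strong convergence to random orbifolds built from the Apollonian and super-Apollonian groups. A parametrix on unweighted $L^2$ controls new eigenvalues only up to a distance $\eps$ from the limiting spectrum, which for us would leave the interval $(1-\eps,1)$ undecided.

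The key point here is that balls grow at the rate $\delta$, rather than $2$, for the measure $e^{-r}d\mathrm{vol}$, uniformly into the cusps. As in Haagerup's inequality \cite{Haa}, the weighted Green's function of $\HH$ is then a bounded operator for $\Re s>\delta/2$. This leaves room to spare at $s=1$, enough to absorb both the error in strong convergence and the surgery behind Theorem \ref{thm:packings}. We collect background in \S\ref{sec:prelims} and give the proofs in \S\ref{sec:pfs}.

\section{Preliminaries}\label{sec:prelims}

\subsection{Kleinian Packings}\label{sec:blocks}
We write points of the upper half-space as $z=(x,y)$, with $x\in\R^2$ and $y>0$. Let $\G$ be admissible, with limit set $\Lambda$, domain of discontinuity $\Omega$ and convex hull $\cH$, and fix $o\in\cH$. Then $\delta<2$ \cite{Sul}, and $\sum_\gamma e^{-\alpha d(o,\gamma o)}$ converges for $\alpha>\delta$ and diverges for $\alpha<\delta$.

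We recall the structure of the cusps \cite{Bow}. If $\infty$ is a parabolic point, its stabilizer $\G_\infty$ is an infinite cyclic group of Euclidean isometries translating along a line $Z\subset\R^2$, and $\Lambda\cap\R^2$ is at finite Hausdorff distance from $Z$. The points at Euclidean distance at least $t_0$ from $Z$, with $t_0$ large, form a \emph{cusp region}, whose quotient by $\G_\infty$ embeds in $\G\bk\HH$. The space $\G\bk(\HH\cup\Omega)$ is the union of a compact set and the images of finitely many cusp regions, which we take disjoint. There is an invariant family of disjoint horoballs at the parabolic points, outside which $\G$ acts cocompactly on the closed unit neighborhood $\cH_1$ of $\cH$. We call this portion of $\cH_1$ \emph{thick}.

A circle packing is \emph{Kleinian} if its residual set is the limit set of a geometrically finite group, and \emph{transitive} if its symmetries act transitively on its circles \cite{KK,KKL}. Such a group has $\delta>1$; see \cite[\S1]{Ed}.

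We shall build packings from blocks. Given $\cD$ as in Theorem \ref{thm:packings}, each gap lies in a dual disc, bounded by the circle through its three vertices. Removing from $\HH$ the open half-spaces over the dual discs leaves the \emph{block} of $\cD$, whose boundary planes we call \emph{walls}. Removing also the half-spaces over the discs of $\cD$ leaves a right-angled ideal polyhedron $P(\cD)$. Its vertices are the points of tangency. It has an ideal triangle on each wall and one \emph{boundary face} for each disc, and each edge lies on one face of each kind. For four mutually tangent discs we get the \emph{Apollonian block}, whose polyhedron is the regular ideal octahedron.

Suppose that finitely many blocks are glued into a connected space $M$ by pairing their walls, triangle to triangle. Send an ideal vertex to $\infty$, scaled so that its two boundary faces are at Euclidean distance $1$. In these \emph{normalized coordinates} the gluings preserve $y$. Hence the polyhedra form a complete manifold of finite volume with totally geodesic boundary and only rank-one cusps. This is the convex core of $M=\G\bk\HH$, and $\G$ is an admissible symmetry group of a Kleinian packing. Orbits of circles correspond to boundary components of the core. The double of the Apollonian block is $\cA\bk\HH$.

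\subsection{Spectral Theory}
For geometrically finite groups of infinite covolume, the spectrum of $\Delta$ below $1$ consists of finitely many eigenvalues, and there is no eigenvalue in $[1,\infty)$ \cite{LP}. If $\delta>1$, the lowest is $\lambda_0=\delta(2-\delta)$, and it is simple with a positive unit eigenfunction $\phi_0$ \cite{Sul}. The resolvent of $\HH$ has kernel
$$
G_s(z,w)=\frac{e^{-(s-1)d}}{4\pi\sinh d},\qquad d=d(z,w).
$$
Throughout, $\sigma=\Re s$. Thus $|G_s|=G_\sigma$, and for $d\ge1$ we have $G_\sigma\asymp e^{-\sigma d}$ and $|\nabla G_s|\ll(1+|s|)G_\sigma$.

For a unitary representation $(\pi,V)$ of $\G$, let $L^2_\pi$ be the space of $f:\HH\to V$ with $f(\gamma z)=\pi(\gamma)f(z)$ which are square-integrable on a fundamental domain $F$. A $\G$-invariant kernel $k$ on $\HH\times\HH$ acts on $L^2_\pi=L^2(F)\otimes V$ by
\begin{equation}\label{eq:twist}
k_\pi=\sum_{\gamma\in\G}a_\gamma\otimes\pi(\gamma),\qquad a_\gamma(z,w)=k(z,\gamma w).
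\end{equation}
The norm of $k_\pi$ is at most that of the kernel $|k|$ on $L^2(\G\bk\HH)$. For the regular representation, $k_\reg$ is the operator with kernel $k$ on $L^2(\HH)$. We write $\sR_\pi(s)$ for the weighted resolvent on $L^2_\pi$. If $\pi$ is the representation on functions of mean zero on $\G/\G'$, then $\sR_\pi=\sR^{\rm new}_{\G'}$.

\begin{theorem}[Bordenave-Collins \cite{BC}; the rate is from \cite{CGTvH}]\label{thm:BC}
Let $\G$ be free of finite rank at least two. Choose a homomorphism $\G\to S_N$ uniformly at random, and let $\pi_N$ be the resulting representation on vectors of mean zero in $\mathbb C^N$. Let $p(\pi)=\sum b_\gamma\otimes\pi(\gamma)$ be a finite sum with matrix coefficients, and let $\eps>0$. Then $\|p(\pi_N)\|\le\|p(\reg)\|+\eps$ with probability $1-O_{p,\eps}(1/N)$.
\end{theorem}

The action is transitive with probability $1-O(1/N)$. Given transitivity, the stabilizer of a point is a uniformly random subgroup of index $N$.

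\subsection{Calculus of Variations}
For real $f$ in the Sobolev space $H^1(M)$, put
$$
q(f)=\int_M\big(|\nabla f|^2-f^2\big).
$$
By min-max, if $q\ge0$ on a subspace of codimension one, then $M$ has at most one eigenvalue below $1$. We use three identities.

First, for a Kleinian packing the complement of the core is the \emph{funnel} $\Sigma\times(0,\infty)$, with metric $dr^2+\cosh^2r\,g_\Sigma$, where $\Sigma$ is the boundary of the core. Write $q=q_{\rm core}+q_{\rm fun}$ accordingly. With $v=f\cosh r$, integration by parts in $r$ gives
\begin{equation}\label{eq:funnel}
q_{\rm fun}(f)=\int_\Sigma\int_0^\infty\Big(|\partial_rv|^2+\frac{|\nabla_\Sigma v|^2}{\cosh^2r}\Big)\,dr\,d\Sigma\ \ge0 .
\end{equation}
The boundary term vanishes because $\tanh0=0$.

Second, if $f(y_0)=0$, then
\begin{equation}\label{eq:cone}
\int_{y_0}^\infty\big(y^2|\partial_yf|^2-f^2\big)\frac{dy}{y^3}=\int_{y_0}^\infty y\,|\partial_y(f/y)|^2\,dy .
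\end{equation}
So on a geodesic cone with ideal apex, $q\ge0$ for functions vanishing on the base.

Third, if $\chi_j$ are finitely many Lipschitz functions with $\sum\chi_j^2=1$, then
\begin{equation}\label{eq:IMS}
q(f)=\sum_jq(\chi_jf)-\int_M\sum_j|\nabla\chi_j|^2f^2 .
\end{equation}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:general} and \ref{thm:packings}}\label{sec:pfs}

\subsection{The Weighted Green's Function}
Let $\G$ be admissible.

\begin{lemma}\label{lem:growth}
If $\alpha>\delta$, then $\int_{\HH}e^{-\alpha d(z,w)}e^{-r(w)}dw$ is bounded uniformly in $z\in\HH$.
\end{lemma}

\begin{proof}
We first show that $S(z)=\sum_\gamma e^{-\alpha d(z,\gamma o)}$ is bounded on $\cH$. It is invariant and continuous, so it suffices to treat $z=(x,y)$ in a horoball at $\infty$, with $x$ bounded. Let $u$ generate $\G_\infty$. The orbit $\G o$ has bounded height and lies over a strip about $Z$. So each coset in $\G_\infty\bk\G$ has a representative with $\gamma o=(x_\gamma,y_\gamma)$ in a fixed bounded Euclidean set, and then $y_\gamma\asymp e^{-d(o,\gamma o)}$. As $\alpha>\delta>1$,
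$$
S(z)\ll\sum_{\gamma\in\G_\infty\bk\G}\ \sum_{j\in\Z}\Big(\frac{y\,y_\gamma}{y^2+j^2}\Big)^\alpha\ll y^{1-\alpha}\sum_\gamma y_\gamma^\alpha\ll1,
$$
where the $j$-th term accounts for the point $u^j\gamma o$.

We use two standard properties of the nearest-point projection $\pr$ to a closed convex set. If $z$ lies in the set, then
\begin{equation}\label{eq:proj}
d(z,w)\ge d(z,\pr w)+d(\pr w,w)-O(1).
\end{equation}
For arbitrary $z,w$, either $d(\pr z,\pr w)=O(1)$ or $d(z,w)\ge d(\pr z,w)-O(1)$.

Next we claim that $\int_{\cH_1}e^{-\alpha d(z,w)}dw$ is bounded for $z\in\cH$. The thick part contributes $O(S(z))$. The intersection of $\cH_1$ with one horoball is convex and lies within a bounded distance of a plane, so its intersection with any ball of radius $t$ has volume $O(e^t)$. By \eqref{eq:proj} it contributes $O(e^{-\alpha d(z,z')})$, where $z'$ is its point nearest to $z$. Unless the horoball contains $z$, the point $z'$ lies on the horosphere, hence within a bounded distance of $\G o$. Each orbit point is that close to boundedly many horoballs. The total is therefore $O(1+S(z))$, proving the claim.

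Now let $\pr$ be the projection to $\cH$. For $z\in\cH$, we use \eqref{eq:proj} and average over the unit ball about $\pr w$ to get
$$
e^{-\alpha d(z,w)-r(w)}\ll\int_{\cH_1}e^{-\alpha d(z,w')}e^{-(\alpha+1)d(w',w)}\,dw' .
$$
Since $\alpha+1>2$, integration in $w$ proves the lemma for $z\in\cH$. For general $z$, this handles those $w$ with $d(z,w)\ge d(\pr z,w)-O(1)$. For the others, $r(w)\ge d(\pr z,w)-O(1)$, and the integrand is $\ll e^{-(\alpha+1)d(z,w)}+e^{-(\alpha+1)d(\pr z,w)}$, whose integral is bounded.
\end{proof}

Say that a weight $0<W\le1$ on $\HH$ has \emph{growth $\alpha$} if its integral over every ball of radius $t$ is $O(e^{\alpha t})$. By Lemma \ref{lem:growth}, $e^{-r}$ has growth $\alpha$ for every $\alpha>\delta$.

\begin{lemma}\label{lem:schur}
Let $W$ have growth $\alpha$, and let $U$ be a discrete group, possibly trivial, of Euclidean isometries of the upper half-space preserving $W$. For $\sigma>\alpha/2$, the kernel $W(z)^{1/2}G_\sigma(z,w)W(w)^{1/2}$ defines a bounded operator on $L^2(U\bk\HH)$. If $\alpha<2$, there is $c>0$ such that
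\begin{equation}\label{eq:hardy}
q(f)\ge c\int Wf^2\qquad\text{for all }f\in H^1(U\bk\HH).
\end{equation}
\end{lemma}

\begin{proof}
We apply Schur's test with the $U$-invariant function $W^{1/2}y^{\alpha/2}$. Writing $z=(x,y)$ and $w=(x',y')$, we must show that
$$
\int_{\HH}G_\sigma(z,w)\,(y'/y)^{\alpha/2}\,W(w)\,dw\ll1 .
$$
The region $d(z,w)\le1$ contributes $O(1)$. Put $m=|x-x'|+y+y'$, so that $e^{d(z,w)}\asymp m^2/(yy')$. For integers $j,l\ge0$, consider the $w$ with $m/y\asymp e^j$ and $m/y'\asymp e^l$. They satisfy $d(z,w)=j+l+O(1)$ and $y'/y\asymp e^{j-l}$, and they lie in a ball of radius $l+O(1)$ about $(x,e^jy)$. The rest of the integral is thus
$$
\ll\sum_{j,l}e^{-\sigma(j+l)}e^{\alpha(j-l)/2}e^{\alpha l}=\sum_{j,l}e^{-(\sigma-\alpha/2)(j+l)}<\infty .
$$
If $\alpha<2$, take $\sigma=1$. We have $\Delta\ge1$ on $U\bk\HH$ by \eqref{eq:cone}, and $G_{1+\eps}\le G_1$. So $W^{1/2}(\Delta-1+\eps^2)^{-1}W^{1/2}$ is bounded uniformly in $\eps>0$. Equivalently, $\int Wf^2\ll q(f)+\eps^2\|f\|^2$. Now let $\eps\to0$.
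\end{proof}

\subsection{A Parametrix}
Meromorphic continuation by a parametrix is classical; see \cite{GZ,GM}. We need one whose error is small in the regular representation on both sides of the line $\Re s=1$.

\begin{proposition}\label{prop:par}
Let $B\subset\{\Re s>\delta/2\}$ be compact. There are $\G$-invariant kernels $\sE_s,\sK_s$, holomorphic in $\Re s>1/2$, with the following properties.
\begin{enumerate}
\item[(i)] $\|\sE_{s,\pi}\|$ is bounded independently of $\pi$, locally uniformly in $s$.
\item[(ii)] For each compact $B'\subset\{\Re s>1/2\}$, the function $\sum_\gamma\sup_{s\in B'}|\sK_s(z,\gamma w)|$ lies in $L^2(F\times F)$.
\item[(iii)] $\|\sK_{s,\reg}\|\le1/4$ for $s\in B$.
\item[(iv)] For finite-dimensional $\pi$, the formula $\sR_\pi(s)=\sE_{s,\pi}(1-\sK_{s,\pi})^{-1}$ continues $\sR_\pi$ meromorphically to $\Re s>1/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
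Partition $\HH$ into the sets $\gamma U_i$, with $0\le i\le m$ and $\gamma\in\G/\G_{(i)}$. Here $U_0$ is a Borel set, relatively compact in $\HH\cup\Omega$, and $\G_{(0)}$ is trivial. For $i\ge1$, $U_i$ is a cusp region with stabilizer $\G_{(i)}$. We may take $F\subset\bigcup U_i$.

For each $i$ use half-space coordinates with $0,\infty\in\Lambda$, the cusp being at $\infty$ if $i\ge1$. Let $\varrho(z)$ be the Euclidean distance from $z$ to $\Lambda\cap\R^2$. Then $y\le\varrho\le|z|$, and $\varrho$ is bounded below on $U_i$. The vertical line over any limit point lies in $\cH$, so
\begin{equation}\label{eq:rho}
y/\varrho(z)\le2e^{-r(z)} .
\end{equation}
Let $\eps>0$ be small. Define $\theta_i$ by smoothing the indicator function of $\{\varrho>\eps\}\subset\R^3$ with a radial mollifier of radius $\eps/2$. For $i=0$, multiply also by $\psi(\eps|z|)$, where $\psi$ is a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then $\theta_i$ is $\G_{(i)}$-invariant and equals $1$ near $U_i$. Modulo $\G_{(i)}$, the set $\supp\theta_i\setminus U_i$ is relatively compact in $\HH\cup\Omega$. Hence the translates of $\supp\theta_i$ by $\G/\G_{(i)}$ have bounded overlap, with a bound depending on $\eps$.

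On $\supp\nabla\theta_i$, either $\varrho\asymp\eps$, or $i=0$ and $|z|\asymp1/\eps$. From \eqref{eq:rho} and $e^{d(z,w)}\ge|z-w|^2/(2yy')$ we get, with constants independent of $\eps$,
\begin{equation}\label{eq:theta}
|\nabla\theta_i|+|\Delta\theta_i|\ll e^{-r},\qquad d(\supp\nabla\theta_i,U_i)\ge\log(1/\eps)-O(1).
\end{equation}

For $w\in\gamma U_i$ put $\theta(z,w)=\theta_i(\gamma^{-1}z)$, and define
$$
\sE_s=e^{-r(z)/2}\,\theta G_s\,e^{-r(w)/2},\qquad
\sK_s=-e^{r(z)/2}\,\big([\Delta_z,\theta]G_s\big)\,e^{-r(w)/2}.
$$
The kernel $\sK_s$ vanishes unless $z\in\supp\nabla\theta(\cdot,w)$. By \eqref{eq:theta}, for $\sigma_1\le\sigma$,
\begin{equation}\label{eq:K}
|\sK_s(z,w)|\ll\eps^{\sigma-\sigma_1}\,e^{-r(z)/2}\,G_{\sigma_1}(z,w)\,e^{-r(w)/2},
\end{equation}
uniformly in $\eps$ and locally uniformly in $s$. Taking $\delta/2<\sigma_1<\min_B\Re s$, Lemmas \ref{lem:growth} and \ref{lem:schur} give (iii) for small $\eps$. Since $G_{5/2}(z,\cdot)$ is integrable, we may also arrange that $\|\sK_{3,\pi}\|<1$ for all $\pi$. Fix such an $\eps$; constants may now depend on it.

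For (i), the part of $|\sE_s|$ coming from $U_i$ acts in three steps. It restricts a function to $\G_{(i)}\bk U_i$, applies the kernel $e^{-r/2}G_\sigma e^{-r/2}$ on $\G_{(i)}\bk\HH$, and then multiplies by $\theta_i$ and sums over $\G/\G_{(i)}$. The last step is bounded by the bounded overlap. The middle step is needed only on $\supp\theta_i$. There $r=d(\cdot,\Pi_i)+O(1)$, where $\Pi_0=\{o\}$ and $\Pi_i$, for $i\ge1$, is the vertical plane over the axis $Z$. The weight $e^{-d(\cdot,\Pi_i)}$ has growth $\alpha$ for every $\alpha>1$, by the last paragraph of the proof of Lemma \ref{lem:growth} with $\Pi_i$ in place of $\cH$. So Lemma \ref{lem:schur} gives (i) for all $\sigma>1/2$.

For (ii), let $\sigma=\min_{B'}\Re s$. By \eqref{eq:K} and the bounded overlap, it suffices to show that
$$
k_i(z,w)=e^{-r(z)/2}e^{-r(w)/2}\sum_{u\in\G_{(i)}}e^{-\sigma d(z,uw)}
$$
is square-integrable for $z\in\supp\nabla\theta_i$ and $w\in U_i$, both taken modulo $\G_{(i)}$. On compact subsets of $\HH\cup\Omega$ we have $e^{-r}\ll y$. Thus $k_0\ll(yy')^{\sigma+1/2}$, which is square-integrable against $y^{-3}y'^{-3}$ since $\sigma>1/2$. For $i\ge1$, let $t$ be the Euclidean distance from $w$ to $Z$. Then $e^{-r(w)}\ll y'/t$, and
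$$
k_i\ll y^{1/2}\Big(\frac{y'}t\Big)^{1/2}\sum_{j\in\Z}\Big(\frac{yy'}{t^2+j^2}\Big)^{\sigma}\ll y^{\sigma+1/2}\Big(\frac{y'}t\Big)^{\sigma+1/2}t^{1-\sigma}.
$$
The range $T\le t\le2T$ contributes $O(T^{1-2\sigma})$ to $\iint k_i^2$, and this is summable over dyadic $T\ge t_0$. This proves (ii).

Finally, on $\HH$ we have $(\Delta_z-s(2-s))(\theta G_s)=\delta_w+[\Delta_z,\theta]G_s$. For $\sigma>2$ the kernels $\theta G_s$ and $[\Delta_z,\theta]G_s$ act boundedly on $L^2_\pi$, and $s(2-s)$ is not in the spectrum. As $\Delta$ is essentially self-adjoint, we may apply the resolvent and obtain $\sE_{s,\pi}=\sR_\pi(s)(1-\sK_{s,\pi})$. If $\dim\pi<\infty$, then $\sK_{s,\pi}$ is compact by (ii), and $1-\sK_{3,\pi}$ is invertible. The analytic Fredholm theorem gives (iv).
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}
(a) Expand $\sK_{s,\pi}=\sum a_\gamma(s)\otimes\pi(\gamma)$ as in \eqref{eq:twist}. For any kernels $b_\gamma$ and any $\pi$,
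$$
\Big\|\sum_\gamma b_\gamma\otimes\pi(\gamma)\Big\|\le\Big\|\sum_\gamma|b_\gamma|\Big\|_{L^2(F\times F)}.
$$
By Proposition \ref{prop:par}(ii) and dominated convergence, we may therefore truncate the sum over $\gamma$, replace $s$ by a point of a finite net in $B$, and compress the remaining coefficients to a finite-dimensional subspace of $L^2(F)$, all with an error that is small uniformly in $\pi$. This gives finitely many matrix polynomials $p_1,\dots,p_J$ such that for each $s\in B$, some $p_j$ satisfies
$$
\|\sK_{s,\pi}-p_j(\pi)\|\le1/8\qquad\text{for every unitary }\pi .
$$
Discard any $p_j$ that is not used. By (iii), $\|p_j(\reg)\|\le3/8$. By Theorem \ref{thm:BC}, with probability $1-O(1/N)$ we have $\|p_j(\pi_N)\|\le1/2$ for all $j$. Then $\|\sK_{s,\pi_N}\|\le5/8$ on $B$, and (i) and (iv) finish the proof.

\medskip
(b) Suppose that there is such a neighborhood $D$, which we may take to be open and convex. Let $\pi_j$ be the representation on functions of mean zero on $\G/\G_j$, and let $v_j$ be the projection to this space of the indicator function of the trivial coset. Then
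$$
\langle\pi_j(\gamma)v_j,\pi_j(\gamma')v_j\rangle=\mathbf 1_{\G_j}(\gamma^{-1}\gamma')-[\G:\G_j]^{-1}.
$$
Fix a nonzero bump function $\varphi\ge0$ near $o$, and put
$$
g_s(\gamma)=\iint\varphi(z)G_s(z,\gamma w)\varphi(w)\,dz\,dw .
$$
Apply the resolvent to the section $\sum_\gamma\varphi(\gamma^{-1}\cdot)\pi_j(\gamma)v_j$ and integrate the result against $\varphi$. This gives vectors $F_j(s)$, holomorphic and uniformly bounded on $D$, which equal $\sum_\gamma g_s(\gamma)\pi_j(\gamma)v_j$ for $\sigma>2$.

Pass to a subsequence along which $\mathbf 1_{\G_j}$ converges pointwise to the indicator function of a subgroup $H$. By Montel's theorem, we may assume that $\langle F_j(s),F_j(\bar s)\rangle$ converges to a function $\Phi$ holomorphic on $D$. For $\sigma>2$, dominated convergence gives
$$
\Phi(s)=\sum_{\gamma^{-1}\gamma'\in H}g_s(\gamma)g_s(\gamma').
$$
Now $G_s$ is $e^{-sd}$ times a positive function of $d$, so the right side is the Laplace transform of a positive measure on $[0,\infty)$. By Landau's theorem it is singular at its abscissa of convergence. It therefore converges at some real $s<\delta/2$. But the terms with $\gamma=\gamma'$ contribute $\gg\sum_\gamma e^{-2sd(o,\gamma o)}=\infty$, a contradiction. \qed

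\subsection{Proof of Theorem \ref{thm:main}}
It remains to treat the $\cA$-invariant functions. We use the Neumann cut of \cite{KKL}, and also exclude a pole at $s=1$, which is needed for Theorem \ref{thm:packings}.

\begin{proposition}\label{prop:base}
The manifold $\cA\bk\HH$ has a maximal spectral gap, and its weighted resolvent has no pole at $s=1$.
\end{proposition}

\begin{proof}
In the Klein model, the regular ideal octahedron is $|x_1|+|x_2|+|x_3|\le1$, with vertices $\pm e_i$. The core consists of two copies of it, glued along the four faces on which $x_1x_2x_3\ge0$. Let $E$ be the spectral subspace for $[0,1)$ of the Neumann Laplacian on the core. It is preserved by all isometries of the core, and $q_{\rm core}$ is negative definite on it. We apply \eqref{eq:cone} three times.
\begin{itemize}
\item Each quarter $\{\pm x_1\ge0,\ \pm x_2\ge0\}$ of an octahedron is a cone with apex $e_3$ or $-e_3$ over a glued face. So no nonzero function in $E$ is odd under the exchange of the two copies, and all are even.
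\item Each half $\{\pm x_i\ge0\}$ is a cone with apex $\pm e_i$ over its face in $\{x_i=0\}$. So functions in $E$ are even in each $x_i$.
\item The piece $\{x_1\ge x_2\ge0,\ x_3\ge0\}$ is a cone with apex $e_1$ over its face in $\{x_1=x_2\}$. So functions in $E$ are symmetric in $x_1,x_2$, and likewise in the other pairs.
\end{itemize}
Thus $E$ consists of functions invariant under the Coxeter group $[3,4,4]$, which contains $\PSL_2(\Z[i])$. The latter has $\lambda_1\ge1$ \cite[Prop.~6.2, p.~407]{EGM}, so $E$ consists of the constants. Hence
\begin{equation}\label{eq:meanzero}
q(f)\ge q_{\rm fun}(f)\ge0\qquad\text{whenever }\int_{\rm core}f=0,
\end{equation}
and the gap is maximal.

Suppose that there is a pole of order $m\ge1$ at $s=1$. Then for some real $\varphi\in C_c^\infty$, the functions $u_\eps=\eps^m(\Delta-1+\eps^2)^{-1}\varphi$ converge locally in $L^2$, as $\eps\downarrow0$, to some $u\ne0$ with $\Delta u=u$. By elliptic regularity the convergence is locally smooth. Moreover
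$$
q(u_\eps)=\eps^m\langle\varphi,u_\eps\rangle-\eps^2\|u_\eps\|^2\le o(1),\qquad \langle u_\eps,\phi_0\rangle=O(\eps^m).
$$
Choose $c_\eps$ so that $f_\eps=u_\eps-c_\eps\phi_0$ has mean zero on the core. Expanding $q(f_\eps)$ and using \eqref{eq:meanzero} gives
$$
q_{\rm fun}(f_\eps)+(1-\lambda_0)c_\eps^2\le o(1)\,(1+|c_\eps|).
$$
So $c_\eps\to0$ and $q_{\rm fun}(f_\eps)\to0$. By \eqref{eq:funnel} and Fatou's lemma, $u\cosh r$ is locally constant on the funnel. Let $\Pi$ be the plane over a circle of the packing. By analyticity, the lift of $u$ equals $c/\cosh d(\cdot,\Pi)$ on all of $\HH$, with $c\neq0$. This function is not $\cA$-invariant, since $\cA$ does not preserve $\Pi$. This is a contradiction.
\end{proof}

A new eigenvalue $s(2-s)$, with $1<s\le2$, gives a pole of $\sR^{\rm new}_{\G'}$ at $s$. So Theorem \ref{thm:main} follows from Proposition \ref{prop:base} and Theorem \ref{thm:general}(a) with $B=[1,2]$. \qed

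\begin{proof}[Proof of Corollary \ref{cor:tower}]
List the nontrivial elements of $\cA$ as $g_1,g_2,\dots$, and suppose that $\G_{j-1}$ has been constructed. It is free and admissible. A fixed nontrivial reduced word fixes a given point of a random action with probability $O(1/N)$, as one sees by revealing the trajectory of the point one letter at a time. So for large $N$, Theorem \ref{thm:general}(a) provides a subgroup $\G_j<\G_{j-1}$ of index $N$ which omits $g_j$ and has no new eigenvalue.
\end{proof}

\subsection{Proof of Theorem \ref{thm:packings}}
We insert one copy of the block of $\cD$ into a large random cover.

First enlarge $\cD$ by placing three discs in one of its gaps, so that together with the three surrounding discs they have the tangency graph of an octahedron. Now $\cD$ has a disc adjacent to four gaps, and its tangency graph has a chordless $4$-cycle. The number of gaps is even, say $2k$.

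\subsubsection*{The cover}
A cover $M_N$ of $\cA\bk\HH$ of degree $N$ consists of $2N$ Apollonian blocks, glued according to a $4$-regular bipartite graph $X$. Color the four discs of each block $1,\dots,4$, compatibly with the covering, and give each wall the color of the disc which it misses. The boundary faces of color $j$ are then glued according to the cubic graph $X_j$ obtained from $X$ by deleting the edges of color $j$. There is an absolute $c_0>0$ such that, for any fixed $\ell$, a random cover has the following properties with probability tending to $1$.
\begin{enumerate}
\item $q(f)\ge c_0\int e^{-r}f^2$ for all $f\in H^1(M_N)$ orthogonal to $\phi_0$.
\item Every set $S$ of at most half the vertices of $X_j$ has at least $c_0|S|$ boundary edges in $X_j$.
\item There are $k$ edges of $X$, including ones of colors $1$ and $2$, whose $\ell$-neighborhoods are disjoint trees.
\end{enumerate}
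Indeed, by Theorem \ref{thm:general}(a) and Proposition \ref{prop:base}, the weighted resolvent of $M_N$ is bounded as $s\downarrow1$, independently of $N$. The same holds once the term coming from $\phi_0$ is removed. Since $\Delta\ge1$ on the orthogonal complement of $\phi_0$, (1) follows as in the proof of \eqref{eq:hardy}. By Theorem \ref{thm:BC}, the second eigenvalue of $X_j$ is at most $2\sqrt2+o(1)$, which gives (2). Finally, (3) holds because the expected number of cycles of any fixed length is bounded.

\subsubsection*{The surgery}
Cut $M_N$ along the $k$ walls in (3), and glue the $2k$ free sides to the walls of the block of $\cD$. By \S\ref{sec:blocks}, we obtain a manifold $M=\G\bk\HH$ and a Kleinian packing $\cP$.

For large $\ell$, each $X_j$ stays connected after the cuts. Otherwise its smallest component would have at most $k$ boundary edges and, by (3), at least $2^{\ell-1}$ vertices, contrary to (2). Each pair of triangles may be glued by any bijection of their sides. We attach the two walls of color $1$ and the two of color $2$ to four gaps around a single disc of $\cD$, so that its face meets faces of colors $2,3$ and $1,4$, respectively. Every other boundary face of $P(\cD)$ also meets a colored face. So the core has connected boundary, and $\cP$ is transitive.

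\subsubsection*{The spectral gap}
Choose $y_0\ge1$, depending only on $\cD$, so that in each polyhedron the regions $\{y>y_0\}$ at the ideal vertices, in normalized coordinates, are disjoint and meet only the faces through their vertex. Let $h=\log(y/y_0)$ in these regions and $h=0$ elsewhere. This is a $1$-Lipschitz function on the core of $M$. Fix $z_0\in P(\cD)$. There is $C_0=C_0(\cD)$ with $d(z,z_0)\le h(z)+C_0$ on $P(\cD)$.

For $L>C_0$, let $\tau(t)=\frac\pi2\min(1,\max(0,t/L))$. On the core put $a=\tau(h)$ and $b=\tau(d(\cdot,z_0)-2L)$, and
$$
\chi_1=\sin a,\qquad\chi_2=\cos a\cos b,\qquad\chi_3=\cos a\sin b .
$$
Extend these functions to the funnel independently of $r$. Then
\begin{equation}\label{eq:grad}
\sum\chi_j^2=1,\qquad\sum|\nabla\chi_j|^2\ll L^{-2}\cosh^{-2}r\ll L^{-2}e^{-r},
\end{equation}
with absolute constants. Let $f\in H^1(M)$. We bound each $q(\chi_jf)$ from below.

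The function $\chi_1f$ lives over the cusps of the core. The part of $M$ over one cusp embeds in $U\bk\HH$, where $U$ is a cyclic group of Euclidean isometries preserving a vertical slab of width $1$. There $r\ge d(\cdot,\Pi)-1$, where $\Pi$ is the middle plane of the slab. As noted in the proof of Proposition \ref{prop:par}, $e^{-d(\cdot,\Pi)}$ has growth less than $2$. The constant in Lemma \ref{lem:schur} does not depend on $U$, so $q(\chi_1f)\ge c_1\int e^{-r}(\chi_1f)^2$ with $c_1>0$ absolute.

The function $\chi_2f$ lives over the ball of radius $3L$ about $z_0$. Consider the tiling of $\HH$ by the block of $\cD$ and by Apollonian blocks filling the $2k$ half-spaces behind its walls. In this tiling the ball meets finitely many blocks. By (3), if $\ell$ is large in terms of $L$, these blocks appear in $M$ in the same configuration. So we may regard $\chi_2f$ as a function on $\HH$, with $r$ the distance to the union of the polyhedra of the tiling. That union lies within a bounded distance, depending only on $\cD$, of the union of the convex hulls of $2k$ Apollonian gaskets. By Lemma \ref{lem:growth}, $e^{-r}$ has growth less than $2$. Lemma \ref{lem:schur} gives $q(\chi_2f)\ge c_2\int e^{-r}(\chi_2f)^2$, with $c_2=c_2(\cD)>0$.

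The function $\chi_3$ vanishes unless $h<L$ and $d(\cdot,z_0)>2L$, so it vanishes on the whole block of $\cD$. Hence $\chi_3f$ may be regarded as an element of $H^1(M_N)$. Under the single linear condition $\chi_3f\perp\phi_0$, property (1) gives $q(\chi_3f)\ge c_0\int e^{-r}(\chi_3f)^2$.

By \eqref{eq:IMS} and \eqref{eq:grad}, on a subspace of codimension one we have
$$
q(f)\ge\big(\min(c_0,c_1,c_2)-O(L^{-2})\big)\int_Me^{-r}f^2 .
$$
Choose $L$ so that this is nonnegative, then $\ell$, and then any sufficiently large $N$. Then $M$ has exactly one eigenvalue.

\subsubsection*{The full symmetry group}
Let $\G^*\supset\G$ be the group of all M\"obius symmetries of $\cP$. The tangency graph of $\cP$ is obtained by gluing the graphs of the lifted blocks along triangles, in the pattern of a tree. So every chordless $4$-cycle lies in a single block, which must be a copy of the block of $\cD$. Thus $\G$ has $O_\cD(1)$ orbits on the nonempty set of ordered chordless $4$-cycles. The stabilizer in $\G^*$ of such a cycle fixes its four points of tangency, and so has order at most two. It follows that $[\G^*:\G]=O_\cD(1)$.

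Eigenfunctions for $\G^*$ therefore lift to $M$, so $\G^*$ has a maximal spectral gap. Its core has volume $\gg_\cD N$. This volume is a M\"obius invariant of $\cP$, so letting $N\to\infty$ gives infinitely many inequivalent packings containing $\cD$. \qed

\end{document}
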